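# Controllability of weakly blowing-up heat equations up to the Keller–Osserman threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2000, Fernández-Cara and Zuazua asked whether a semilinear heat equation is globally null controllable when the nonlinearity grows like $|s|\log^p(1+|s|)$ with $3/2\le p\le2$. In one space dimension we prove that it is, in arbitrarily small time, for every nonlinearity of this growth. In every dimension we prove the same for a class containing $a\,s\log^p(1+|s|)$, for all $a\in\mathbb R$ and $p\le2$. Both results extend to a sharp integral condition of Keller–Osserman type. We also show that the one-dimensional heat equation with a bounded real potential $V(t,x)$ has observability constant $\exp(C(1+T^{-1}+\|V\|_\infty^{1/2}))$, with the optimal exponent $1/2$ in place of $2/3$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a smooth bounded connected open set, let $\omega\subset\Omega$ be open and nonempty, and let $f:\mathbb R\to\mathbb R$ be locally Lipschitz. All functions are real valued. We consider

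$$y_t-\Delta y+f(y)=h\mathbf 1_\omega\ \text{ in }(0,T)\times\Omega,\qquad y=0\ \text{ on }(0,T)\times\partial\Omega. \tag{1}$$

A *trajectory* is a weak solution $y\in C([0,T];L^2)\cap L^2(0,T;H^1_0)$ for which $y$ and $h$ are bounded. We call (1) *globally controllable* if, for every $T>0$, every $y_0\in L^\infty(\Omega)$ and every trajectory $y^*$ on $[0,T]$, there is a trajectory with $y(0)=y_0$ and $y(T)=y^*(T)$. When $f(0)=0$, this includes global null controllability in arbitrarily small time.

### Previous results

Fernández-Cara and Zuazua [FZ] proved global controllability when $f(s)=o(|s|\log^{3/2}|s|)$; see also Barbu [B]. They gave counterexamples of growth $|s|\log^p|s|$ for every $p>2$, and left the range $3/2\le p\le2$ open. Aniţa and Tataru [AT] showed that small-time null controllability fails for $p>2$ even for the dissipative term $s\log^p(1+|s|)$.

The best result in the gap is due to Le Balc'h [LB]. For $f(s)=o(|s|\log^2|s|)$ satisfying a sign condition, he steers any datum to a state of one sign. Under a further dissipation condition he deduces null controllability in *large* time. He leaves open small-time null controllability, the focusing term $-s\log^p(1+|s|)$, and the endpoint $p=2$. The gap is still listed as open in [St, §4].

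The exponent $3/2$ comes from the factor $\exp(C\|V\|_\infty^{2/3})$ in the observability constant of the linear equation with potential $V(t,x)$. Duyckaerts, Zhang and Zuazua [DZZ] showed that $2/3$ is optimal for systems in even dimensions, and asked whether $1/2$ holds for scalar equations. Zhu and Zhuge [ZZ] obtained improved bounds for Lipschitz potentials, and the exponent $1/2$ for time-independent potentials on an interval. X. Zhu [Zh] treats bounded $V(t,x)$ on an interval and measurable observation sets, but does not obtain this exponent.

### New results

A *gauge* is a positive function $\kappa\in C^1([1,\infty))$ such that $1\le u\kappa'(u)/\kappa(u)\le m$ for some constant $m$. The relevant condition is

$$\int_1^\infty\frac{du}{\kappa(u)}=\infty. \tag{O}$$

It holds for $\kappa(u)=u$ and for $\kappa(u)=u\log(e+u)$. It fails for $\kappa(u)=u^{p/2}$ with $p>2$.

**Theorem 1.** *Let $n=1$ and let $\kappa$ be a gauge satisfying* (O). *If*
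$$|f(s)|\le C|s|\,\kappa(\log|s|)^2\qquad(|s|\ge e),$$
*then* (1) *is globally controllable.*

With $\kappa(u)=u$, this solves the problem of [FZ] on an interval. It includes $p=2$ with an arbitrary coefficient, and requires no sign or symmetry condition.

**Theorem 2.** *Let $n\ge1$ and let $\kappa$ be a gauge satisfying* (O). *Suppose that there is $G\in C^1([1,\infty))$ such that*
$$|G'(u)|\le C\frac{\kappa(u)^2}{u},\qquad |f(s)-sG(\log|s|)|\le C|s|\frac{\kappa(\log|s|)^2}{\sqrt{\log|s|}}\quad(|s|\ge e).$$
*Then* (1) *is globally controllable.*

With $\kappa(u)=u$ and $G(u)=au^p$, this covers, in any domain and from any control region,
$$f(s)=a\,s\log^p(1+|s|)+O(|s|\log^{3/2}|s|),\qquad a\in\mathbb R,\quad 0\le p\le2 .$$

**Theorem 3.** *Let $\Omega=(0,1)$. There is $C=C(\omega)$ such that, for all $T>0$ and $V\in L^\infty((0,T)\times\Omega)$, every solution of $\varphi_t-\varphi_{xx}+V\varphi=0$ with Dirichlet conditions and $\varphi(0)\in L^2$ satisfies*
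$$\|\varphi(T)\|_{L^\infty}\le \exp\Big(C\big(1+T^{-1}+\|V\|_\infty^{1/2}\big)\Big)\int_0^T\!\!\int_\omega|\varphi|\,dx\,dt .$$

The exponent $1/2$ is optimal if there is a point $x_0\in\Omega\setminus\overline\omega$. Indeed, the Dirichlet ground state of $-\partial_x^2+k^2(x-x_0)^2$ is a stationary solution for a potential of size $O(k^2)$. By Agmon's estimate it is $O(e^{-ck})$ on $\omega$; see [LL, §3.1].

Condition (O) is also optimal.

**Corollary 4.** *Let $n\ge1$ and $\Omega\setminus\overline\omega\ne\emptyset$. Let $\kappa$ be any gauge, and put $f(s)=s\,\kappa(\max\{1,\log|s|\})^2$. Then* (1) *is globally null controllable in every time $T>0$ if and only if* (O) *holds.*

For $n\ge2$ we do not treat all nonlinearities of the critical growth. In particular, Theorem 2 does not cover the even function $|s|\log^p(1+|s|)$ with $3/2<p\le2$.

### Method

Our use of exponential weights resembles that of Laurent and Léautaud [LL] for the vanishing viscosity limit. Conjugation by an exponential $e^u$ exchanges a large gradient drift $\nabla u$ with a large potential $|\nabla u|^2$, so that exponential costs are governed by an Agmon distance. They start from the drift and obtain lower bounds on the cost. We start from the potential and choose the drift.

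A solution of size $e^u$ creates a potential of size $\kappa(u)^2$. We therefore choose $u$ to satisfy the corresponding eikonal relation $|\nabla u|\asymp M\kappa(u)$, with $M$ large. Condition (O) says exactly that such a weight can cross the whole domain without becoming infinite.

An ordinary Carleman estimate with this weight still loses a factor $\sqrt u$. We recover it in two ways.

* For Theorem 2, we linearize $f$ at the weight instead of at the unknown solution. The resulting potential is Lipschitz and goes into the symmetric part of the conjugated operator, as in [ZZ]. The remainder is treated as a source, as the whole nonlinearity is in [ELM].
* For Theorems 1 and 3, we prove a logarithmic gradient bound for *sign-changing* solutions of a transport–diffusion equation. Such bounds are classical for positive solutions (Moser [Mo]; the Li–Yau estimates used in [LL]). Ours comes from a Lyapunov functional of the kind introduced by Zelenyak [Ze].

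## 2. Standard tools

For a circle $\mathbb T$ of times, put $Q=\mathbb T\times\Omega$ and
$$X=H^1(\mathbb T;L^2(\Omega))\cap L^2(\mathbb T;H^2\cap H^1_0(\Omega)).$$
An unmarked norm is that of $L^2(Q)$. We use the following facts.

**(S1)** The operators $\pm\partial_t-\Delta$ are isomorphisms from $X$ to $L^2(Q)$, by Fourier expansion. The embedding $X\subset L^2(Q)$ is compact. If $n=1$, then $X\subset C(\overline Q)$.

**(S2) Local boundedness** [LSU, Ch. III, §8]. Let $Q_r=(t_0-r^2,t_0+r^2)\times(B(x_0,r)\cap\Omega)$, with $r$ small. Suppose that $z\in X$ satisfies $|\pm z_t-\Delta z|\le C_0r^{-2}|z|+|F|$ in $Q_r$. Then, for $(n+2)/2<q\le\infty$,
$$\sup_{Q_{r/2}}|z|\le C(n,q,C_0)\Big(r^{-\frac{n+2}2}\|z\|_{L^2(Q_r)}+r^{2-\frac{n+2}q}\|F\|_{L^q(Q_r)}\Big).$$
Near $\partial\Omega$, this is the interior estimate for the subsolution $|z|$ extended by zero.

**(S3) Linear null controllability** ([FZ, §3] and the maximum principle). Given $\tau,\Lambda>0$, there is $C$ with the following property. If $|V|\le\Lambda$ and $z_0\in L^\infty$, the Dirichlet problem $z_t-\Delta z+Vz=h\mathbf 1_\omega$ has a solution with $z(0)=z_0$, $z(\tau)=0$ and $\|z\|_\infty+\|h\|_\infty\le C\|z_0\|_\infty$.

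In the next lemma, $z$ satisfies Dirichlet conditions. In time, it is either periodic or subject to $z(0)=z_0$ and $z(\tau)=0$.

**Lemma 5.** *Let $N(t,x,s)$ be measurable in $(t,x)$ and continuous in $s$. Let $S,\Lambda,Z$ be bounded functions with $\Lambda,Z\ge0$, and let $C_*>0$. Assume that:*

1. *$|N(t,x,s)|\le\Lambda(t,x)|s|$ whenever $|s|\le Z(t,x)$;*
2. *for each $V$ with $|V|\le\Lambda$, the equation $z_t-\Delta z+Vz=S+h\mathbf 1_\omega$ has a solution with $|z|\le Z$ and $|h|\le C_*$.*

*Then $z_t-\Delta z+N(t,x,z)=S+h\mathbf 1_\omega$ has a solution with the same bounds.*

*Proof.* The set $\mathcal V=\{V:|V|\le\Lambda\}$ is convex and weakly compact in $L^2$. Let $\mathcal Z$ be the set of $z$ satisfying the side conditions, $|z|\le Z$, and $|z_t-\Delta z|\le\Lambda Z+|S|+C_*$. It is convex and compact in $L^2$.

To $(V,z)\in\mathcal V\times\mathcal Z$ associate all pairs $(V',z')\in\mathcal V\times\mathcal Z$ such that $V'z=N(\cdot,z)$ and $z'$ is a solution as in assumption 2 for the potential $V$. This set is nonempty and convex. The graph is closed, since the product of a weakly and a strongly convergent sequence, both uniformly bounded, converges weakly. The Kakutani–Fan–Glicksberg theorem gives a fixed point. ∎

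Apply the lemma to $N=f(\bar y+s)-f(\bar y)$, with $S=0$ and $Z=1$, and use (S3). This gives the usual local result in a uniform form.

**(S4)** Given $\tau,R>0$, there is $\varrho>0$ with the following property. If $\bar y$ is a trajectory on $[0,\tau]$ with $|\bar y|\le R$, and $\|y_0-\bar y(0)\|_\infty\le\varrho$, then a trajectory joins $y_0$ to $\bar y(\tau)$ in time $\tau$.

## 3. The weight, and reduction to a periodic problem

Fix $T$, $y_0$, and a trajectory $y^*$ with control $h^*$. Choose $\tau\le T/5$ so small that the solution $y^0$ with datum $y_0$ and control $h^*$ is bounded on $[0,5\tau]$. Let $\chi(t)$ be smooth, equal to $1$ for $t\le2\tau$ and to $0$ for $t\ge3\tau$. Put
$$\hat y=\chi y^0+(1-\chi)y^*,\qquad S=h^*\mathbf 1_\omega-\big(\hat y_t-\Delta\hat y+f(\hat y)\big),$$
$$N(t,x,s)=f(\hat y(t,x)+s)-f(\hat y(t,x)).$$
The function $S$ is bounded and supported in $2\tau\le t\le3\tau$. We regard $S$ and $N$ as measurable functions of $t\in\mathbb T=\mathbb R/5\tau\mathbb Z$.

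### The weight

Replace $\kappa$ by a large multiple of $\int_1^2\kappa(ur)\phi(r)\,dr$, where $\phi\ge0$ is a smooth bump function. This is a comparable gauge, so the hypotheses are unchanged. We may thus assume that $\kappa$ is smooth, $\kappa(u)\ge u$, and $|\kappa^{(j)}(u)|\le C_j\kappa(u)/u^j$.

Fix balls $\omega_0\Subset\omega_1\Subset\omega_2\Subset\omega_3\Subset\omega$. By the lemma of Fursikov and Imanuvilov [FI], there is $\eta\in C^\infty(\overline\Omega;[0,1])$ that is positive in $\Omega$, vanishes on $\partial\Omega$, and has $\nabla\eta\neq0$ on $\overline\Omega\setminus\omega_0$. Choose $\theta\in C^\infty(\mathbb T;[0,2])$ equal to $0$ on $[-\tau,\tau]$ and to $2$ on $[2\tau,3\tau]$.

For parameters $A\ge M\ge2$, solve
$$U'=M\kappa(U),\qquad U(0)=A.$$
By (O), the solution exists on $[0,\infty)$. Define
$$\zeta=\eta(x)+\theta(t),\qquad u=U(\zeta),\qquad K=U'(\zeta)=M\kappa(u),\qquad B=U(2).$$

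Through Section 6, the constants $C,c>0$ may depend on the objects fixed so far, but not on $M$ or $A$. We always take $M$ large first, and then $A$ large depending on $M$.

The properties of $\kappa$ give
$$u\ge A,\qquad Mu\le K\le CMu^m,\qquad U''(\zeta)\ge \frac{K^2}u,\qquad |U^{(j)}(\zeta)|\le C_j\frac{K^j}{u^{j-1}}. \tag{2}$$
So the derivatives of $u$ of order $j\ge1$ are $O(K^j/u^{j-1})$. Also, any fixed expression $CK^j$ is at most $e^{\sqrt u}$ once $A$ is large.

Write $\zeta_0,u_0,K_0$ for the values at a point $(t_0,x_0)$. As long as $U\le2u_0$, we have $U'\le2^mK_0$. Hence
$$|\zeta-\zeta_0|\le 2^{-m-1}\frac{u_0}{K_0}\quad\Longrightarrow\quad \frac{u_0}2\le u\le2u_0,\quad 2^{-m}K_0\le K\le2^mK_0. \tag{3}$$
In particular, on the cylinder $Q_{1/K_0}$ centered at that point, $K\asymp K_0$ and $|u-u_0|\le C$. We always apply (S2) on these cylinders.

Finally, $U(2)\ge e^MU(1)\ge4U(1)$. Therefore
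$$u\ge B\ \text{ on }\operatorname{supp}S,\qquad 3u-B\le-A\ \text{ for }|t|\le\tau. \tag{4}$$

### The reduction

**Proposition 6.** *Assume the hypotheses of Theorem 1 or of Theorem 2. For $M$ large and all sufficiently large $A$, there are $z\in X$ and $h\in L^\infty(Q)$ such that*
$$z_t-\Delta z+N(t,x,z)=S+h\mathbf 1_\omega,\qquad |z|\le e^{3u-B}. \tag{5}$$

*Proof of Theorems 1 and 2 from Proposition 6.* The function $\bar y=\hat y+z$ is a trajectory on $[0,5\tau]$. By (4), $|z|\le e^{-A}$ on $[0,\tau]\cup[4\tau,5\tau]$. Choose $A$ so that $e^{-A}\le\varrho$, where $\varrho$ is given by (S4) with $R=\|\hat y\|_\infty+1$.

Use (S4) to join $y_0$ to $\bar y(\tau)$. Follow $\bar y$ until time $4\tau$. Use (S4) again to join $\bar y(4\tau)$ to $y^*(5\tau)$. Then follow $y^*$ until time $T$. ∎

**Cutting off.** It suffices to find $z\in X$ that satisfies (5) with $h=0$ on $\mathbb T\times(\Omega\setminus\overline{\omega_3})$. Indeed, multiply $z$ by a smooth function $0\le\chi_1(x)\le1$ that vanishes near $\overline{\omega_3}$ and equals $1$ outside a compact subset of $\omega$. Interior parabolic estimates bound $\nabla z$ on $\operatorname{supp}\nabla\chi_1$. The resulting error is therefore bounded and supported in $\omega$, and we take it as $h$. The same applies to the linear equation, with a bound on $h$ depending only on bounds for $z$, $V$ and $S$.

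## 4. Proof of Proposition 6 in the setting of Theorem 2

Extend $G$ by the constant $G(1)$ on $(-\infty,1]$. Put
$$\psi=u-B,\qquad W=G(\psi),\qquad \gamma=\frac{\kappa(u)^2}{u},\qquad \Gamma=\frac{K^2}{\sqrt u}=M^2\gamma\sqrt u .$$
Since $\kappa(r)^2/r$ is increasing and doubling, $|G'(r)|\le C\gamma$ for $r\le3u$. Thus $W$ is Lipschitz, and
$$|W|\le C\frac{K^2}{M^2},\qquad |W_t|+|\nabla W|\le C\frac{K^3}{M^2u}. \tag{6}$$

**Lemma 7.** *If $|s|\le e^{\psi+\sqrt u}$, then*
$$|N(t,x,s)-Ws|\le CM^{-2}\,\Gamma\,(|s|+e^\psi).$$

*Proof.* We may assume $s\ne0$. Note that $|s|\le e^{2u}$. We first show that
$$|N(t,x,s)-sG(\log|s|)|\le C\gamma\sqrt u\,|s|. \tag{7}$$
If $|s|\le2\|\hat y\|_\infty+2e$, the left side is at most $C|s|$, because $f$ is locally Lipschitz.

Otherwise put $y=\hat y+s$, so that $e\le|s|/2\le|y|\le2|s|$. The expression to be estimated is
$$\big[f(y)-yG(\log|y|)\big]+\big[yG(\log|y|)-sG(\log|s|)\big]-f(\hat y).$$
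The first bracket is $O(\gamma\sqrt u|s|)$ by hypothesis. The second is $O(\gamma\log(2|s|))$ by the mean value theorem, since $y-s$ is bounded. The last term is bounded. This proves (7).

It remains to note that
$$|s|\,|G(\log|s|)-G(\psi)|\le C\gamma|s|\,\big|\log|s|-\psi\big|\le C\gamma\big(\sqrt u\,|s|+e^\psi\big).$$
For $|s|\le e^\psi$, the last step uses $r|\log r|\le1$ with $r=|s|e^{-\psi}$. ∎

**Lemma 8.** *Let $P^*=-\partial_t-\Delta+W$. For $M$ large, $A\ge M$ and $\varphi\in X$,*
$$\|\Gamma e^u\varphi\|\le C\big(\|e^uP^*\varphi\|+\|\Gamma e^u\varphi\|_{L^2(\mathbb T\times\omega_0)}\big).$$

*Proof.* By density we may take $\varphi$ smooth. Put $v=e^u\varphi$ and $a=|\nabla u|^2-u_t-W$. Then $e^uP^*\varphi=\mathcal Sv+\mathcal Av$, where
$$\mathcal Sv=-\Delta v-av,\qquad \mathcal Av=-v_t+2\nabla u\cdot\nabla v+(\Delta u)v .$$
Integration by parts, using periodicity and the Dirichlet condition, gives
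$$(\mathcal Sv,\mathcal Av)=\int_Q2D^2u(\nabla v,\nabla v)+\int_Q\Big(\nabla u\cdot\nabla a-\frac{a_t}2-\frac{\Delta^2u}2\Big)v^2-\int_{\mathbb T\times\partial\Omega}\partial_\nu u\,(\partial_\nu v)^2 .$$
The boundary contribution is nonnegative, since $\partial_\nu u=K\partial_\nu\eta\le0$.

We have $D^2u=U''\nabla\eta\otimes\nabla\eta+KD^2\eta$. By (2),
$$D^2u\ge-CK,\qquad \nabla u\cdot\nabla|\nabla u|^2\ge2|\nabla\eta|^4\Gamma^2-CK^3 .$$
By (2) and (6), the other terms satisfy
$$|a_t|+|\nabla u\cdot\nabla u_t|\le CK^3,\qquad |\Delta^2u|\le C\frac{\Gamma^2}{u^2},\qquad|\nabla u\cdot\nabla W|\le C\frac{\Gamma^2}{M^2}.$$
Since $K^3\le\Gamma^2/M$ and $u\ge M$, we obtain
$$(\mathcal Sv,\mathcal Av)\ge\int_Q\Big(2|\nabla\eta|^4-\frac CM\Big)\Gamma^2v^2-C\int_QK|\nabla v|^2 .$$

Next, $K\le\Gamma/M$ and $K|a|+|\Delta K|\le CK^3$. Therefore
$$\int_QK|\nabla v|^2=\int_QKv\,\mathcal Sv+\int_Q\Big(Ka+\frac{\Delta K}2\Big)v^2\le\frac CM\big(\|\mathcal Sv\|^2+\|\Gamma v\|^2\big).$$
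For large $M$ it follows that
$$\|e^uP^*\varphi\|^2\ge\|\mathcal Sv\|^2+2(\mathcal Sv,\mathcal Av)\ge\int_Q\Big(4|\nabla\eta|^4-\frac CM\Big)\Gamma^2v^2 .$$
Since $|\nabla\eta|\ge c$ outside $\omega_0$, the lemma follows. ∎

**The linear problem.** Lemma 8 also holds with $e^\psi$ in place of $e^u$. So, for $F\in L^2(Q)$, the linear form
$$\big(e^\psi P^*\varphi,\ \Gamma e^\psi\varphi|_{\mathbb T\times\omega_0}\big)\longmapsto\int_QF\varphi\qquad(\varphi\in X)$$
is well defined and has norm at most $C\|\Gamma^{-1}e^{-\psi}F\|$.

Apply the Riesz theorem in the closure of its domain. We obtain $z,h\in L^2$, depending linearly and continuously on $F$, with $\int zP^*\varphi=\int(F+h\mathbf 1_{\omega_0})\varphi$ for all $\varphi\in X$. By (S1), $z=\mathcal TF$ defines a bounded operator $\mathcal T:L^2(Q)\to X$, and
$$z_t-\Delta z+Wz=F\ \text{ outside }\mathbb T\times\omega_0,\qquad \|e^{-\psi}z\|\le C\|\Gamma^{-1}e^{-\psi}F\| .$$

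**The nonlinear problem.** Let $\Pi z$ be the truncation of $z$ at the levels $\pm e^{\psi+\sqrt u}$. Define
$$\Phi(z)=\mathcal T\big(S-N(\cdot,\Pi z)+W\Pi z\big).$$
This map is continuous and compact on $L^2(Q)$. By (4), $|S|\le Ce^\psi$. Also $\Gamma\ge M^2$. Lemma 7 therefore gives
$$\|e^{-\psi}\Phi(z)\|\le CM^{-2}\big(1+\|e^{-\psi}z\|\big).$$
For large $M$, Schauder's theorem gives a fixed point with $\|e^{-\psi}z\|\le1$.

Outside $\omega_0$, this fixed point satisfies $|z_t-\Delta z|\le CK^2(|z|+e^\psi)$. By (S2) with $q=\infty$, for large $A$,
$$|z|\le CK^{(n+2)/2}e^\psi\le e^{\psi+\sqrt u}\le e^{3u-B}\qquad\text{outside }\mathbb T\times\omega_1.$$
So $\Pi z=z$ there, and $z$ solves the nonlinear equation there. Cutting off proves Proposition 6 in this case, and hence Theorem 2. ∎

## 5. A logarithmic inequality for sign-changing solutions

**Lemma 9.** *Let $I=(x_-,x_+)$ have length $\ell$. Let $J$ be a time interval of length $3\vartheta$, with middle third $J'$. Suppose that $v\in H^1(J;L^2(I))\cap L^2(J;H^2\cap H^1_0(I))$ satisfies*
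$$v_t=v_{xx}+v+bv_x+g,\qquad |v|\le\sinh H,$$
*where $b,H\ge0$ are constants. If $b>0$, suppose also that $v$ vanishes near $x_-$. Write $\langle\cdot\rangle$ for the average over $I$, and put*
$$E=1+v^2+v_x^2,\qquad d(t)=\big\langle (v_{xx}+v)^2/E\big\rangle^{1/2}.$$
*Then, for almost every $t$,*
$$\max_{\overline I}\sqrt E\le e^{\ell d(t)}\min_{\overline I}\sqrt E, \tag{8}$$
*and*
$$\int_{J'}d^2\,dt\le2\int_J\big\langle g^2/E\big\rangle\,dt+8\log(2+H)+\frac{128H^2}{\vartheta}. \tag{9}$$

*Proof.* Put $w=v_{xx}+v$. Then $(\log\sqrt E)_x=v_xw/E$. Since $|v_x|\le\sqrt E$, the Cauchy–Schwarz inequality gives (8).

*Step 1: a Lyapunov functional.* Define
$$\mathcal L(v,p)=\frac p{\sqrt{1+v^2}}\arctan\frac p{\sqrt{1+v^2}}-\frac12\log(1+v^2+p^2),\qquad \mathcal F(t)=\langle\mathcal L(v,v_x)\rangle .$$
Direct differentiation gives
$$\mathcal L_p=\frac1{\sqrt{1+v^2}}\arctan\frac p{\sqrt{1+v^2}},\qquad \mathcal L_{pp}=\frac1{1+v^2+p^2},\qquad p\mathcal L_p-\mathcal L=\frac12\log(1+v^2+p^2).$$
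Differentiating the last identity in $v$ gives $p\mathcal L_{pv}-\mathcal L_v=v/(1+v^2+p^2)$. Hence
$$\partial_x\big[\mathcal L_p(v,v_x)\big]-\mathcal L_v(v,v_x)=w/E .$$

For smooth $v$ vanishing at $x_\pm$, it follows that $\mathcal F'=-\langle wv_t/E\rangle$. The time-integrated identity extends by density to the stated class. Indeed, that class embeds in $C(\overline J;H_0^1)$, the functional is continuous on $H^1_0$, and $0<1/E\le1$.

Inserting the equation, we find
$$\mathcal F'=-d^2-\frac b{2\ell}\big[\log E\big]_{x_-}^{x_+}-\langle wg/E\rangle\le-\frac12d^2+\frac12\langle g^2/E\rangle. \tag{10}$$
Here we used that $E(x_-)=1\le E(x_+)$ when $b>0$.

*Step 2: the functional is bounded by its dissipation.* We claim that
$$|\mathcal F|\le2Hd+\log(2+H). \tag{11}$$
Write $v=\sinh\alpha$ and $\beta=\arctan\alpha_x$. Then $|\alpha|\le H$, $\alpha(x_\pm)=0$, and
$$E=(1+\alpha_x^2)\cosh^2\alpha,\qquad \beta_x=\frac{w\cosh\alpha}E-\tanh\alpha .$$
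Integrating by parts and using $\cosh\alpha\le\sqrt E$, we obtain
$$\langle\alpha_x\beta\rangle=-\langle\alpha\beta_x\rangle=\langle\alpha\tanh\alpha\rangle+r,\qquad |r|\le Hd .$$
Therefore
$$\mathcal F=r+\langle\alpha\tanh\alpha-\log\cosh\alpha\rangle-\big\langle\log\sqrt{1+\alpha_x^2}\big\rangle .$$

The function $\alpha\tanh\alpha-\log\cosh\alpha$ takes values in $[0,\log2]$. For the last term, note that $\cos\beta+\beta\sin\beta\ge1$ when $|\beta|<\pi/2$. Dividing by $\cos\beta$ gives $\sqrt{1+\alpha_x^2}\le1+\alpha_x\beta$. By Jensen's inequality,
$$0\le\big\langle\log\sqrt{1+\alpha_x^2}\big\rangle\le\log(1+H+Hd)\le\log(1+H)+Hd .$$
This proves (11).

*Step 3: a cutoff in time.* Let $\chi$ equal $1$ on $J'$, vanish at the ends of $J$, and be affine in between. Multiply (10) by $\chi^2$, integrate by parts, and use (11):
$$\frac12\int\chi^2d^2\le\frac12\int_J\langle g^2/E\rangle+\int\chi|\chi'|\big(4Hd+2\log(2+H)\big).$$
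Now $4H\chi|\chi'|d\le\frac14\chi^2d^2+16H^2\chi'^2$, while $\int\chi|\chi'|=1$ and $\int\chi'^2=2/\vartheta$. This gives (9). ∎

## 6. Proof of Proposition 6 in the setting of Theorem 1

By scaling, assume $\Omega=(0,1)$. The following estimate tolerates arbitrary measurable potentials of size $\varepsilon K^2$. An absorption argument in Lemma 8 would allow only $\varepsilon K^2/\sqrt u$.

**Lemma 10.** *There is $\varepsilon>0$ such that the following holds for $M$ large and then $A$ large. If $|V|\le\varepsilon K^2$, $\varphi\in X$ and $F=-\varphi_t-\varphi_{xx}+V\varphi$, then*
$$\max_{\overline Q}e^u|\varphi|\le\|e^{2u}F\|+\|e^{2u}\varphi\|_{L^2(\mathbb T\times\omega_2)} .$$

*Proof.* Constants will be chosen in the order $\rho,\sigma,R,\varepsilon,M,A$, independently of $V$ and $\varphi$. The constants $C,c$ below do not depend on $R$ or $\varepsilon$.

Suppose the inequality fails. Normalize so that its left side equals $1$ and is attained at $(t_0,x_0)$. Both terms on the right are then less than $1$.

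If $x_0\in\overline{\omega_1}$, then (S2) with $q=2$ gives
$$e^{-u_0}=|\varphi(t_0,x_0)|\le CK_0^{3/2}e^{-2u_0},$$
which is false for large $A$. By reflection we may therefore assume that $x_0$ lies to the right of $\overline{\omega_1}$. To the right of $\omega_0$ we have $\eta'\le-c$.

*Step 1: rescaling at the maximum.* Put $k=-u_x(t_0,x_0)$, so that $k\asymp K_0$. Introduce variables $(s,\xi)$ by
$$t=t_0-s/k^2,\qquad x=x_0+\xi/k .$$
For $R\ge1$, consider the rectangle
$$D=\{|s|<2Ru_0\}\times I,\qquad I=\big(-\rho u_0,\ \min\{\rho u_0,\,k(1-x_0)\}\big).$$
In $D$ we have $|x-x_0|\le C\rho u_0/K_0\le C/M$ and $|t-t_0|\le CRu_0/K_0^2$. Fix $\rho\in(0,1)$ small. Then, for large $M$ and $A$, (3) holds throughout $D$, the point $x$ stays to the right of $\omega_0$, and $t$ covers less than one period.

By (2), and since $K_0/u_0\ge M$, for large $M$ we have in $D$
$$u_{xx}=U''\eta'^2+K\eta''\ge c\frac{K_0^2}{u_0},\qquad |u(t,x)-u(t_0,x)|\le \frac{CRu_0}{K_0}\le1 .$$
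Taylor's formula gives a constant $c_1\in(0,1)$, independent of $R,M,A$, such that
$$u\ge u_0-\xi+c_1\xi^2/u_0-1\qquad\text{in }D. \tag{12}$$

*Step 2: conjugation to a transport–diffusion equation.* Put $\sigma=c_1\rho^2/32$ and
$$\tilde v=e^{(1+\sigma)u_0-\xi}\varphi .$$
From $|\varphi|\le e^{-u}$ and (12), we get
$$|\tilde v(0,0)|=e^{\sigma u_0},\qquad|\tilde v|\le e^{1+\sigma u_0}\ \text{ in }D,\qquad |\tilde v|\le e^{1-\sigma u_0}\ \text{ where }|\xi|\ge\rho u_0/4. \tag{13}$$
The equation becomes
$$\tilde v_s=\tilde v_{\xi\xi}+2\tilde v_\xi+\tilde v-\tilde V\tilde v+\tilde F,\qquad \tilde V=k^{-2}V,\quad \tilde F=k^{-2}e^{(1+\sigma)u_0-\xi}F .$$
Here $|\tilde V|\le C\varepsilon\le1$ for small $\varepsilon$. By (12) and (3), $(1+\sigma)u_0-\xi\le2u$. Hence $\|\tilde F\|_{L^2(D)}\le k^{-1/2}\le1$.

Let $J=(-\frac32Ru_0,\frac32Ru_0)$. Choose a cutoff $0\le\chi(\xi)\le1$ with bounded first and second derivatives, equal to $1$ for $|\xi|\le\rho u_0/2$ and to $0$ for $|\xi|\ge\rho u_0/2+1$.

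By (13), for large $A$ the $L^2$ norm of $\tilde v$ on $D\cap\{|\xi|\ge\rho u_0/4\}$ is at most $1$. The local energy (Caccioppoli) inequality then bounds $\tilde v_\xi$ by $C$ in $L^2(J\times(I\cap\operatorname{supp}\chi'))$. Thus $v=\chi\tilde v$ satisfies
$$v_s=v_{\xi\xi}+2v_\xi+v-\tilde Vv+F_1,\qquad\|F_1\|_{L^2(J\times I)}\le C. \tag{14}$$
It vanishes near the left end of $I$. It also vanishes at the right end, either by the cutoff or by the Dirichlet condition.

Apply Lemma 9 with $b=2$, $H=u_0$, $\vartheta=Ru_0$ and $g=-\tilde Vv+F_1$. Since $g^2/E\le2\tilde V^2+2F_1^2$, we obtain
$$\int_{J'}d^2\,ds\le\Big(C\varepsilon^2R+\frac{128}R\Big)u_0+8\log(2+u_0)+C. \tag{15}$$

*Step 3: a lower bound.* Compare (14) with the equation on the whole line having drift $2$, zeroth-order coefficient $2$ and source $|F_1|$. The heat kernel at time $r$ has $L^2$ norm $Cr^{-1/4}$. So, for $-\sigma u_0/4\le s\le0$, Duhamel's formula gives
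$$e^{\sigma u_0}=|v(0,0)|\le e^{2|s|}\big(\|v(s)\|_\infty+C|s|^{1/4}\big).$$
For large $A$ it follows that $\|v(s)\|_\infty\ge e^{\sigma u_0/3}$ at all these times.

Since $E=1$ at the left end of $I$ and $|I|\le2u_0$, inequality (8) gives $d(s)\ge\sigma/6$. Therefore
$$\int_{J'}d^2\,ds\ge\frac{\sigma^3}{144}\,u_0. \tag{16}$$

Choose $R$, and then $\varepsilon$, so that $C\varepsilon^2R+128/R\le\sigma^3/288$. Since $u_0\ge A$, inequalities (15) and (16) are incompatible for large $A$. ∎

**End of the proof.** Let $|V|\le\varepsilon K^2$. By (4),
$$\Big|\int_QS\varphi\Big|\le Ce^{-B}\max_{\overline Q} e^u|\varphi| .$$
Combine this with Lemma 10 and the duality argument of Section 4. We obtain $z\in X$ such that
$$z_t-z_{xx}+Vz=S\ \text{ outside }\mathbb T\times\omega_2,\qquad\|e^{-2u}z\|\le Ce^{-B}.$$
Since $|S|\le Ce^{u-B}$, estimate (S2) with $q=\infty$ gives, for large $A$,
$$|z|\le CK^{3/2}e^{2u-B}\le e^{3u-B}\qquad\text{outside }\mathbb T\times\omega_3 .$$
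After cutting off, assumption 2 of Lemma 5 holds with $\Lambda=\varepsilon K^2$ and $Z=e^{3u-B}$.

It remains to check assumption 1. For bounded $s$ use that $f$ is locally Lipschitz, and for large $|s|$ use the growth hypothesis. For $|s|\le e^{3u}$ this gives
$$|N(t,x,s)|\le C\kappa(u)^2|s|=CM^{-2}K^2|s| .$$
So assumption 1 holds once $M^2\ge C/\varepsilon$. Lemma 5 now proves Proposition 6, and hence Theorem 1. ∎

## 7. Proof of Theorem 3

We may assume that $\omega$ is an interval. In this section constants depend only on $\omega$.

Restrict the solution to a final time interval of length $\min\{T/2,\,1,\,\|V\|_\infty^{-1/2}\}$. It then suffices to prove the inequality with constant $e^{C/T}$ when
$$T\le1,\qquad T^2\|V\|_\infty\le1,\qquad \varphi\in H^1(0,T;L^2)\cap L^2(0,T;H^2\cap H^1_0).$$
Put $\mu(t)=\|\varphi(t)\|_\infty$, and assume $\mu(0)>0$. The maximum principle gives $\mu(t')\le e^{1/T}\mu(t)$ for $0\le t\le t'\le T$.

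Let $\Lambda\ge2$, and set
$$k=\frac\Lambda T,\qquad\vartheta=\frac{k^2T}3\ge1,\qquad\delta=\frac{e^{1/T}\mu(0)}{\sinh\vartheta},\qquad v(t,x)=\frac1\delta\,\varphi\Big(\frac t{k^2},\frac xk\Big).$$
Lemma 9 applies with $\ell=k$, $b=0$, $H=\vartheta$ and $g=-(1+k^{-2}V)v$. Since $g^2/E\le4$,
$$\int_{J'}d^2\le24\vartheta+8\log(2+\vartheta)+128\vartheta\le162\,\vartheta .$$
So $d\le18$ on at least half of $J'$.

Return to the original variables, and put $\mathcal E=(\delta^2+\varphi^2+k^{-2}\varphi_x^2)^{1/2}$. By (8), on a set of times of measure at least $T/6$,
$$R:=\max_x\mathcal E\le e^{18k}\min_x\mathcal E .$$

Fix such a time, and let $\nu=\|\varphi(t)\|_{L^1(\omega)}$. The mean value theorem on $\omega$ gives $\min\mathcal E\le\delta+C\|\varphi(t)\|_{L^\infty(\omega)}$. Also
$$\|\varphi(t)\|_{L^\infty(\omega)}^2\le\frac1{|\omega|}\int_\omega\varphi^2+2\int_\omega|\varphi\varphi_x|\le CkR\nu .$$
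Hence $R\le e^{18k}(\delta+C\sqrt{kR\nu})$. Young's inequality gives $\mu(t)\le R\le e^{Ck}(\delta+\nu)$.

Average over these times and use $\mu(T)\le e^{1/T}\mu(t)$. With $C_1\ge1$ independent of $\Lambda$, we obtain
$$\mu(T)\le e^{C_1\Lambda/T}\Big(\int_0^T\!\!\int_\omega|\varphi|+e^{-\Lambda^2/(3T)}\mu(0)\Big).$$
Take $\Lambda=6C_1$ and $a=C_1\Lambda$. Then
$$e^{-a/T}\mu(T)-e^{-2a/T}\mu(0)\le\int_0^T\!\!\int_\omega|\varphi| .$$

We finish with Miller's telescoping argument [Mi]. Apply the last inequality on each interval $(T_{j+1},T_j)$, where $T_j=2^{-j}T$:
$$e^{-a/T_{j+1}}\mu(T_j)-e^{-a/T_{j+2}}\mu(T_{j+1})\le\int_{T_{j+1}}^{T_j}\!\int_\omega|\varphi| .$$
Since $\mu$ is bounded, summing over $j\ge0$ gives $\mu(T)\le e^{2a/T}\int_0^T\int_\omega|\varphi|$. ∎

## 8. Proof of Corollary 4

If (O) holds, apply Theorem 2 with $G=\kappa^2$.

Suppose (O) fails. We use a barrier that is independent of the control, as in [AT]. The function $f$ is odd and increasing. Its primitive satisfies $\int_0^sf\ge cs^2\kappa(\log s)^2$ for large $s$. Hence
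$$\int^\infty\Big(\int_0^sf\Big)^{-1/2}ds<\infty .$$
Fix a ball $D\Subset\Omega\setminus\overline\omega$. By the theorem of Keller and Osserman [K, O], there is $Y\ge0$ with $\Delta Y=f(Y)$ in $D$ and $Y\to\infty$ at $\partial D$.

Let $y$ be any trajectory with $y(0)=1$. The comparison principle gives $y\ge-Y$ in $D$. Let $D'\Subset D$ be a smaller ball. Let $\underline y$ solve the uncontrolled equation in $D'$, with initial value $1$ and boundary value $-\max_{\overline{D'}}Y$. Then $y\ge\underline y$ in $D'$.

The function $\underline y$ does not depend on the control, and it is positive near the center of $D'$ up to some time $T_0>0$. So no control achieves $y(T)=0$ when $T\le T_0$. ∎
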